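# High-breakdown regression is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least trimmed squares and its interval-CVaR generalization tolerate a constant fraction of outliers in every dimension $d$. We prove that no polynomial-time estimator can match this robustness unless NP = RP. For every $\gamma>0$, each efficient regression- and scale-equivariant estimator has worst-case breakdown point at most $d^{-1+\gamma}$, even on designs in general position. The exponent is optimal. The same threshold holds without equivariance, for i.i.d. data with corrupted responses and a design whose one-dimensional marginals are all nearly Cauchy. The proof rests on a reduction from satisfiability to a real subspace in which every approximately sparse vector is close to a combination of satisfying assignments.

## 1. Results

Let $Q_t(\theta)$ be the empirical $t$-quantile of the squared residuals $(y_i-\langle x_i,\theta\rangle)^2$. The interval-CVaR (In-CVaR) estimator [LP] minimizes
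$$F(\theta)=\frac1{\beta-\alpha}\int_\alpha^\beta Q_t(\theta)\,dt .$$
The case $\alpha=0$ is least trimmed squares [R]. You and Liu [YL] prove robustness guarantees for global minimizers of $F$, and compute the estimator by a local method. This leaves open a question that has accompanied high-breakdown regression since the 1980s: can *any* polynomial-time estimator be as robust as trimming?

### Breakdown point

A design $X$ with rows $x_1,\dots,x_n\in\mathbb R^d$ is in *general position* if any $d$ rows are linearly independent. An estimator $T$ is *regression and scale equivariant* if
$$T(X,ty+X\theta)=t\,T(X,y)+\theta .$$
Its *breakdown point* at $(X,y)$ is the smallest fraction of observations whose replacement can make $T$ unbounded [RL]. We call $T$ polynomial-time if, on rational data, it can be computed to any requested number of bits in polynomial time.

**Theorem 1.** *Assume NP ≠ RP. Let $T$ be a polynomial-time, regression and scale equivariant estimator. Fix $\gamma>0$ and an integer polynomial $n(d)\ge d$. For infinitely many $d$ there is a data set of size $n(d)$, with design in general position, at which the breakdown point of $T$ is at most $d^{-1+\gamma}$. Only responses need to be replaced.*

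### Estimation from independent samples

Suppose an algorithm receives i.i.d. rational samples
$$y=\langle x,\theta^*\rangle+\zeta+e,\qquad \Pr(e\ne0)\le\varepsilon. \tag{1}$$
Here $\zeta$ is a uniform sign independent of $(x,e)$, and the corruption $e$ may depend on $x$. Polynomial time means polynomial in $d$ and the bit length of the samples. We measure an error $u=\hat\theta-\theta^*$ by
$$\operatorname{err}(u)=\operatorname{median}|\langle x,u\rangle| .$$

Call the design *$\kappa$-Cauchy* if, for every $u\neq0$, there is a scale $\lambda(u)>0$ such that $\langle x,u\rangle/\lambda(u)$ is within Kolmogorov distance $\kappa$ of the standard Cauchy law. This is a dimension-free anti-concentration condition. Throughout, $0<\kappa\le0.01$, so that
$$0.9\,\lambda(u)\le\operatorname{err}(u)\le1.1\,\lambda(u).$$

**Theorem 2.** *Assume NP ≠ RP, and fix $\gamma>0$, $\kappa$ and an integer $c\ge1$. No randomized polynomial-time algorithm achieves*
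$$\operatorname{err}(\hat\theta-\theta^*)\le 2^{d^c}$$
*with probability $2/3$ for all large $d$ and all models (1) with a $\kappa$-Cauchy design and $\varepsilon=d^{-1+\gamma}$.*

The following upper bounds use standard arguments, including the subsampling idea of [RL]. They show that the obstruction is purely computational and that the exponent is optimal.

**Proposition 3.**

(a) *For $d\ge4$ and $n\ge4d$, a polynomial-time equivariant estimator has breakdown point at least $1/(2d)$ at every design in general position.*

(b) *In model (1) with a $\kappa$-Cauchy design and $\varepsilon\le1/20$, take $\alpha\le1/2$, $\beta=3/4$ and $n\ge Cd$, where $C$ is an absolute constant. With probability $1-e^{-\Omega(n)}$, every In-CVaR minimizer has error at most $16$.*

(c) *If moreover $\varepsilon=O((\log d)/d)$, error $O(1)$ is achievable in polynomial time.*

### The underlying reduction

Let $\operatorname{tail}_s(v)$ be the $\ell_1$ norm of $v$ after its $s$ entries of largest magnitude are deleted.

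**Theorem 4.** *Fix $\delta\in(0,1)$. A deterministic polynomial-time algorithm maps a 3-CNF formula $\varphi$ to integers $s\ge|\varphi|$ and $N\in[s,s^{1+\delta}]$ and a rational basis of a subspace $V\subseteq\mathbb R^N$, with these properties.*

1. *Each satisfying assignment $a$ has an associated nonzero vector $w_a\in V\cap\{0,1\}^N$ with at most $s^\delta$ ones.*
2. *Every $v\in V$ satisfies*
$$\operatorname{dist}_{\ell_1}\big(v,\operatorname{span}\{w_a\}\big)\le s^\delta\operatorname{tail}_s(v).$$

### Previous results

Bernholt [B] proved that exact computation of least trimmed squares and several other specific estimators is NP-hard. Hardt and Moitra [HM] asked whether any estimator can be both efficient and robust. For hyperplanes in general position, their algorithm tolerates an outlier fraction of about $1/d$. They also proved hardness of subspace recovery under the small-set expansion hypothesis.

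Approximately solving overdetermined real systems is NP-hard [GR], as is approximating the sparsest vector in a real subspace [BGLR]. For the latter problem, Hair and Sahai [HS] recently reached the factor $N^{1-\delta}$. These results do not promise that the fit is *identifiable*, and a robust estimator has no obligation when it is not. Kudria and Luo [KL] proved hardness of unique decoding at any constant fraction of the minimum distance, over fixed finite fields.

Efficient robust regression is possible under stronger assumptions, such as certifiable hypercontractivity [KKM] or isotropy with bounded fourth moments [PJL]. Lower bounds in such settings typically concern restricted classes of algorithms; see, for example, [ABCS].

To my knowledge, no earlier result excluded a polynomial-time equivariant estimator with constant breakdown point. Theorem 4 adds uniqueness and $\ell_1$ stability to the near-linear gap of [HS] over the reals.

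Theorem 4 also has a consequence for lattices. If $\varphi$ has one solution, the lattice $V\cap\mathbb Z^N$ has successive minima $\lambda_1\le s^{\delta/2}$ and $\lambda_2>s^{1/2}$. If $\varphi$ has none, then $\lambda_1>s^{1/2}$. With [VV], Euclidean unique-SVP is therefore NP-hard under randomized reductions at factor $(\text{rank})^{1/2-\gamma}$, improving the constant factor of [KL].

**Techniques.** Signed tables with consistent projections come from [DKRS]. Lossless expanders are also used to isolate labels in [HS]. Our three-axis construction is modeled on tensor-code testing [BS]. The main new step is Lemma 9, which reconstructs an entire signed table with $\ell_1$ error control and can be applied recursively.

**Scope.** Our hard designs are heavy-tailed. We do not settle the complexity of robust regression under a dimension-free fourth-moment bound.

## 2. From Theorem 4 to regression

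We may take $\gamma\in(0,1)$ rational. Let $S$ be the symmetric stable variable with characteristic function $e^{-|t|^p}$. As $p\uparrow1$, it converges in law to a standard Cauchy variable. Fix a rational $p\in[1/2,1)$ for which the Kolmogorov distance is at most $\kappa/2$, and put
$$r=1/p,\qquad \delta=\gamma(r-1)/8 .$$

By Valiant and Vazirani [VV], NP = RP follows from a randomized polynomial-time procedure that never accepts an unsatisfiable 3-CNF and accepts a uniquely satisfiable one with probability at least $1/2$. Apply Theorem 4 to the formula. We may assume that $s$ is large.

### The acceptance test

If $V\perp\mathbf 1$, reject. Otherwise choose $v_0\in V$ with $\langle\mathbf 1,v_0\rangle=1$, and a basis $v_1,\dots,v_d$ of $V\cap\mathbf 1^\perp$. Write $v(u)=\sum_{j=1}^d u_jv_j$.

The formula is satisfiable exactly when $V$ has a nonzero vector with at most $s$ nonzero entries. A sparsest vector is determined up to scale by $d$ of its zero coordinates. So if $d$ is below any given constant, we decide by enumeration.

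Otherwise we obtain a candidate $\theta$ from the estimator and
$$\text{accept if and only if }\ \operatorname{tail}_s(v_0-v(\theta))<1/s. \tag{2}$$
An unsatisfiable formula is never accepted, because in that case
$$1\le\|v_0-v(\theta)\|_1\le s^\delta\operatorname{tail}_s(v_0-v(\theta)).$$

From now on, suppose there is exactly one satisfying assignment, with vector $w$. Define $\theta_0$ by $v_0-v(\theta_0)=w/\|w\|_1$. Test (2) accepts whenever $\|v(\theta-\theta_0)\|_1<1/s$.

If $v\perp\mathbf 1$ and $t\in\mathbb R$, then $\|tw\|_1=|\langle\mathbf 1,v-tw\rangle|\le\|v-tw\|_1$. Theorem 4 therefore gives
$$\|v(u)\|_1\le2s^\delta\operatorname{tail}_s(v(u))\qquad\text{for all }u. \tag{3}$$

### The samples

Let $\tilde S$ be a rational random variable, samplable in polynomial time, with two properties:

- it has no atom heavier than $2^{-N^2}$;
- it can be coupled with $S$ so that $|\tilde S-S|\le N^{-2}$ with probability at least $1-N^{-2}$.

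To obtain it, evaluate the sampling formula of [CMS] to finite precision and append $N^2$ random low-order bits.

Let $\rho$ be the power of two in $[s^{-1+\gamma/2},2s^{-1+\gamma/2})$. Draw $\xi\in\mathbb R^N$ with $\xi_i=b_i\tilde S_i$, where $b_i\sim\text{Bernoulli}(\rho)$ and all variables are independent. Set
$$x=(\langle\xi,v_j\rangle)_{j=1}^d,\qquad y_0=\langle\xi,v_0\rangle .$$
Then $y_0-\langle x,\theta_0\rangle=\langle\xi,w\rangle/\|w\|_1$. Since $d\le s^{1+\delta}$ and $\delta\le\gamma/8$,
$$\Pr(y_0\ne\langle x,\theta_0\rangle)\le\rho s^\delta\le2s^{-\gamma/4}d^{-1+\gamma}\le d^{-1+\gamma}/10. \tag{4}$$

**Lemma 5.** *For large $s$, the design is $\kappa$-Cauchy with $\lambda(u)=\rho^r\|v(u)\|_p$.*

*Proof.* Write $z=v(u)$ and normalize $\|z\|_p=1$. Entries outside the largest $s$ have magnitude at most $s^{-r}$, so $\operatorname{tail}_s(z)\le s^{1-r}$. By (3), $\|z\|_1\le2s^{\delta+1-r}$.

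Let $Y=\rho^{-1}\sum_i b_i|z_i|^p$. The von Bahr–Esseen inequality [vBE] states that $\mathbb E|\sum Z_i|^r\le2\sum\mathbb E|Z_i|^r$ for independent centered variables and $1\le r\le2$. Since $\mathbb E|b_i-\rho|^r\le2\rho$, it gives
$$\mathbb E|Y-1|^r\le4\rho^{1-r}\|z\|_1\le8s^\delta(\rho s)^{1-r}\le8s^{-3\delta}.$$

With exact stable variables, $\langle x,u\rangle/\lambda(u)$ has the law of $Y^rS$, where $S$ is independent of $Y$. Outside an event of probability $1/N$, rounding changes this quantity by at most
$$N^{-2}\rho^{-r}\sum_i b_i|z_i|\le N^{-2}Y^r .$$
It therefore converges in law to $S$, uniformly in $u$. The distribution function of $S$ is continuous, so the convergence holds in Kolmogorov distance. ∎

**Lemma 6.** *For polynomially bounded $n$, a design of $n$ independent copies of $x$ is in general position with probability $1-o(1)$.*

*Proof.* Let $a_1,\dots,a_N\in\mathbb R^d$ be the rows of the matrix with columns $v_1,\dots,v_d$. By (3), every proper subspace of $\mathbb R^d$ misses more than $s$ of these rows. Sample $j$ is a combination of the rows in a random index set $B_j$ of rate $\rho$. We may realize $B_j$ so that it contains two independent random sets of rate $\rho/2$.

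Fix $t\le d$ samples and expose their $2t$ smaller sets in turn. While the span of the exposed rows is proper, each set fails to enlarge it with probability at most $e^{-\rho s/2}$. A final dimension below $t$ requires at least $t$ failures, so it has probability at most $4^te^{-t\rho s/2}$. The union bound over all choices of samples is
$$\sum_{t\ge1}\big(4ne^{-\rho s/2}\big)^t=o(1).$$

Outside this event, the rows of any $t\le d$ samples span at least $t$ dimensions. By Rado's transversal theorem, from any $d$ of the sets $B_j$ we can then select linearly independent rows, one from each. The determinant of those $d$ samples is thus a nonzero polynomial of degree $d$ in the variables $\tilde S$. By the Schwartz–Zippel lemma it vanishes with probability at most $d2^{-N^2}$. A union bound over $n^d$ determinants completes the proof. ∎

**Proof of Theorem 1.** Suppose that for all large $d$ the breakdown point exceeds $d^{-1+\gamma}$ at every such data set. Draw $n=n(d)$ samples $(x,y_0)$ and write the response vector as $X\theta_0+e$. By Lemma 6, (4) and Markov's inequality, with probability at least $0.8$ the design is in general position and $e$ has at most $d^{-1+\gamma}n$ nonzero entries.

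We now use the classical exact-fit argument [RL]. For every $t$, the data $(X,X\theta_0+te)$ arise from $(X,X\theta_0)$ by replacing these few responses. Hence
$$T(X,X\theta_0+te)=\theta_0+t\,T(X,e)$$
is bounded in $t$, which forces $T(X,e)=0$. So $T$ returns $\theta_0$ on our data. Its output, computed to polynomially many bits, passes test (2). This gives NP = RP. ∎

**Proof of Theorem 2.** Put $\Lambda=3s^32^{d^c}$ and give the algorithm samples $(x,\Lambda y_0+\zeta)$. By (4) and Lemma 5, they satisfy its hypotheses with $\theta^*=\Lambda\theta_0$. For every $u$,
$$\|v(u)\|_1\le\|v(u)\|_p=\rho^{-r}\lambda(u)\le2s^2\operatorname{err}(u).$$
If $\operatorname{err}(\hat\theta-\theta^*)\le2^{d^c}$, then $\hat\theta/\Lambda$ passes test (2). This gives NP = RP. ∎

## 3. Proof of Theorem 4

We first express satisfiability by linear constraints on a few exponentially long tables. We then repeatedly replace each table by its projections to smaller spaces. Projections of an $\ell$-dimensional space will need only $\ell^{O(1)}$ seeds, however large the sparsity $s$ is. This keeps the total cost polynomial.

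Throughout this section $s=2^k$, where $k$ is large and will be chosen at the end.

### 3.1 Systems of tables

A *table* is a function $\mu:G\to\mathbb R$ on a finite $\mathbb F_2$-vector space, and $\|\mu\|$ is its $\ell_1$ norm. For a map $g$, the pushforward is
$$(g\mu)(z)=\sum_{g(x)=z}\mu(x).$$
We write $\mu/K$ for the pushforward to $G/K$. Pushforwards and restrictions increase neither the norm nor the number of nonzero entries.

A *system* has table variables and constraints of three types:

- **(L)** A sum of at most three terms $\pm\mu_j(\cdot+u)$ is zero, where the tables involved share a space.
- **(S)** $\mu_j\mathbf 1_{\{x_i=b\}}=0$ for a coordinate $i$ and a bit $b$.
- **(P)** $g\mu_j-g'\mu_{j'}=0$ for linear maps $g,g'$ into a common space.

Its *size* is the number of variables and constraints. Its *width* is the largest dimension of a space involved. It is *elementary* if all its tables share one space and it has no (P) constraints.

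For an assignment $\mu=(\mu_j)$, put $|\mu|=\max_j\|\mu_j\|$. Its *defect* $\operatorname{def}(\mu)$ is the largest norm of the left side of a constraint. The assignment is *sparse* if it has at most $s$ nonzero entries in total.

A system $\mathcal S'$ *simulates* $\mathcal S$ at *cost* $B\ge1$ if its size is at most $B$ times that of $\mathcal S$ and there is a linear map $E$ between assignments with these properties.

1. $E$ sends solutions to solutions. Each table of $E\mu$ is a pushforward of a restriction of one table of $\mu$. Each table of $\mu$ has an unrestricted pushforward among the tables of $E\mu$.
2. For every sparse assignment $\nu$ of $\mathcal S'$, there is a sparse assignment $\mu$ of $\mathcal S$ with
$$|\nu-E\mu|+\operatorname{def}(\mu)\le B\operatorname{def}(\nu).$$

Since $|E\mu|\le|\mu|$, simulations compose and their costs multiply.

To *split* a table $\mu$ along coordinate $i$, introduce tables $\mu^0,\mu^1$ with the constraints
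$$\mu-\mu^0-\mu^1=0,\qquad \mu^b\mathbf 1_{\{x_i\ne b\}}=0\quad(b=0,1).$$
If these hold up to error $\Delta$, then
$$\|\mu^b-\mu\mathbf 1_{\{x_i=b\}}\|\le3\Delta. \tag{5}$$

**Lemma 7.** *A system of width at most $\ell$ is simulated by an elementary system on $\mathbb F_2^\ell$ at cost $\ell^{O(1)}$.*

*Proof.* Embed every space as a coordinate subspace of $\mathbb F_2^\ell$, extend the linear maps, and add (S) constraints for the unused coordinates. Decode by restricting to the original subspaces. This changes each table by at most $\ell$ times the defect, so it is a simulation of cost $O(\ell)$.

By Gaussian elimination, every linear map on $\mathbb F_2^\ell$ is a product of $O(\ell^2)$ maps of the form $g(x)=x+x_iu$. These include transvections and coordinate deletions. To apply such a map to $\mu$, split $\mu$ along $i$ and introduce
$$\mu'=\mu^0+\mu^1(\cdot+u).$$
By (5), defect $\Delta$ implies $\|\mu'-g\mu\|\le7\Delta$. These errors add along a chain of maps.

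Replace each (P) constraint by two such chains and an equality between their ends. Decode by forgetting the auxiliary tables. ∎

### 3.2 Condensers

A family of maps $h_\sigma$, with a uniformly random seed $\sigma$, is an *$(M,\eta)$-condenser* if
$$\mathbb E_\sigma|h_\sigma(T)|\ge(1-\eta)|T|\qquad\text{whenever }|T|\le M.$$
We need two facts. The first is the $\ell_1$ restricted isometry property of [BGIKS].

**(C1)** Let $\mu$ have at most $M$ nonzero entries. In each fiber of $h_\sigma$, choose a *leader*, a point maximizing $|\mu|$. The expected $\ell_1$ mass of the non-leaders is at most $\eta\|\mu\|$. Consequently,
$$\mathbb E\|h_\sigma\mu\|\ge(1-2\eta)\|\mu\|.$$
Indeed, the total mass of the leaders is $\int_0^\infty|h_\sigma(\{x:|\mu(x)|>t\})|\,dt$.

**(C2)** Errors add when condensers are composed with independent seeds. They also add under products $h_\sigma\times h'_\sigma$ with a shared seed.

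The first claim is immediate. For the second, let $T_x$ be the slice of $T$ with first coordinate $x$, and choose leaders for the weights $|T_x|$. Then
$$|(h_\sigma\times h'_\sigma)(T)|\ge\sum_x|h'_\sigma(T_x)|-\sum_{x\text{ not a leader}}|T_x| .$$
Take expectations and use (C1).

**Lemma 8.** *For each $\beta\in(0,1]$ there is $c_\beta$ with the following property. If $\ell\ge2$ and $c_\beta\log\ell\le b\le\ell$, one can construct in time $\ell^{O_\beta(1)}$ a $(2^b,\ell^{-3})$-condenser consisting of at most $\ell^{c_\beta}$ linear maps $\mathbb F_2^\ell\to\mathbb F_2^{b'}$, where $b'\le(1+\beta)b$.*

*Proof.* We use [GUV, Theorem 3.3]. Let $P$ be irreducible of degree $\ell$ over $\mathbb F_q$. For $\sigma\in\mathbb F_q$, send a polynomial $f$ of degree less than $\ell$ to
$$\big((f^{h^i}\bmod P)(\sigma)\big)_{0\le i<t}.$$
That theorem says these maps form an $(h^t,(\ell-1)(h-1)t/q)$-condenser. They are $\mathbb F_2$-linear when $h$ and $q$ are powers of two, as observed in [C]. The polynomial $P$ can be found deterministically in polynomial time [Sh].

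Put $L=\lceil\log_2\ell\rceil$ and take
$$h=2^{\lceil15/\beta\rceil L},\qquad q=2^{5L}h,\qquad t=\lceil b/\log_2h\rceil .$$
Restrict the maps to $\mathbb F_2^\ell$. The error is at most $\ell^{-3}$. For large enough $c_\beta$,
$$b'=t\log_2q\le(b+\log_2h)(1+\beta/3)\le(1+\beta)b. \qquad∎$$

### 3.3 Frames and gluing

Let $G=\mathbb F_2^\ell$, with $\ell$ large, and put $\eta=\ell^{-2}$. A *frame* consists of subspaces $K^j_\sigma\subseteq G$ for $j\in\{1,2,3\}$ and $\sigma\in[R]$, together with subspaces
$$K^{1,i}_\sigma\subseteq K^1_\sigma\cap\{x_i=0\}\qquad(i\in[\ell]),$$
satisfying the two conditions below. Its *width* is the largest codimension of these subspaces.

**(F1)** The following quotient maps are $(4s,\eta)$-condensers:

- $G\to G/K^j_\sigma$, with $\sigma$ random;
- $G/K^j_{\sigma_j}\to G/(K^1_{\sigma_1}+K^2_{\sigma_2}+K^3_{\sigma_3})$, with $\sigma_j$ fixed and the other two seeds random;
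- $G/K^{1,i}_\sigma\to G/(K^{1,i}_\sigma+K^2_\tau)$, with $\sigma$ fixed and $\tau$ random.

**(F2)** Let $\{j,j',j''\}=\{1,2,3\}$, and let $C$ be a coset of a subspace in family $j$. For each $\sigma$, let $C'_\sigma$ be empty or a coset of $K^{j'}_\sigma$, and let $C''_\sigma$ be empty or a coset of $K^{j''}_\sigma$. Suppose $C,C'_\sigma,C''_\tau$ meet pairwise for all but a $14\eta$ fraction of pairs $(\sigma,\tau)$. Then some point lies in at least $0.9R$ of the $C'_\sigma$ and at least $0.9R$ of the $C''_\tau$.

**Lemma 9 (gluing).** *Let $\nu^j_\sigma$ be tables on $G/K^j_\sigma$ with $t\le s$ nonzero entries in total. Suppose that for all $j\ne j'$ and all $\sigma,\tau$, the pushforwards of $\nu^j_\sigma$ and $\nu^{j'}_\tau$ to $G/(K^j_\sigma+K^{j'}_\tau)$ differ in norm by at most $\Delta$. Then some table $\mu$ on $G$, with at most $t$ nonzero entries, satisfies*
$$\|\nu^j_\sigma-\mu/K^j_\sigma\|\le3R\Delta/\eta\qquad\text{for all }j,\sigma.$$

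*Proof.* A *cell* is a position in one of the $3R$ tables, regarded as a coset in $G$. Each point of $G$ lies in $3R$ cells.

*Step 1: choose a support.* Mark the $t$ cells where $\nu$ is nonzero, and start with $X=\varnothing$. While some $x\notin X$ lies in at least $1.8R$ marked cells, add it to $X$ and mark all its cells.

After $q\le s$ steps, at most $t+1.2Rq$ cells are marked. By (F1), the points of $X$ occupy at least $3(1-\eta)Rq\ge2.7Rq$ cells. Hence $1.5Rq\le t$. The process therefore stops with $|X|\le t$ and at most $2s$ marked cells.

Choose $\mu$ supported on $X$ to minimize
$$W=\frac1R\sum_{j,\sigma}\|f^j_\sigma\|,\qquad f^j_\sigma=\nu^j_\sigma-\mu/K^j_\sigma .$$
The residual $f$ is supported on marked cells and has the same pairwise discrepancies as $\nu$. It suffices to prove $W\le3\Delta/\eta$. Suppose instead that $3\Delta<\eta W$.

*Step 2: find a cell that is usually isolated.* Fix seeds $(\sigma_1,\sigma_2,\sigma_3)$ and a coset $z$ of $K^1_{\sigma_1}+K^2_{\sigma_2}+K^3_{\sigma_3}$. In each of the three residual tables, choose a leader among the cells inside $z$. Let $e(z)$ be the sum of

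- the $\ell_1$ mass of all non-leaders inside $z$, and
- the $\ell_1$ mass inside $z$ of the three pairwise discrepancies.

For random seeds, (F1) and (C1) give
$$\mathbb E\sum_ze(z)\le\eta W+3\Delta<2\eta W.$$

Call a cell $C\subseteq z$ of these three tables *good* for these seeds if $|f(C)|>2e(z)$. The cells in $z$ that are not good have mass at most $7e(z)$: the non-leaders contribute at most $e(z)$, and each leader at most $2e(z)$. So the expected mass of cells that are not good is less than $14\eta W$.

By averaging, some cell $C$ with $f(C)\ne0$ is good for all but a $14\eta$ fraction of choices of the other two seeds. Fix this cell, and let $j$ be its family.

*Step 3: match the leaders.* Let $D,D'$ be the leaders of two different tables in $z$. Evaluate the discrepancy of these tables on the coset of their common quotient that contains $D$. This coset contains $D'$ exactly when $D\cap D'\ne\varnothing$, and all other contributions come from non-leaders. Therefore
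$$\big|f(D)-\mathbf 1_{\{D\cap D'\ne\varnothing\}}f(D')\big|\le e(z). \tag{6}$$

Suppose $C$ is good. Then it is a leader. By (6), each other leader $D$ meets $C$ and satisfies
$$f(D)/f(C)>1/2,\qquad |f(D)|>e(z).$$
A second application of (6) shows that these two leaders meet each other. Each is also strictly heavier than every other cell of its table inside $z$.

Define $C'_\sigma$ to be the heaviest cell of table $(j',\sigma)$ that meets $C$, provided its value divided by $f(C)$ exceeds $1/2$. Otherwise let $C'_\sigma$ be empty. Define $C''_\tau$ in the same way for family $j''$. All cells of these tables that meet $C$ lie in $z$. Hence, whenever $C$ is good for $(\sigma,\tau)$, the other two leaders are exactly $C'_\sigma$ and $C''_\tau$.

*Step 4: improve $\mu$.* By (F2), some point $x$ lies in at least $1.8R$ of the cells $C'_\sigma,C''_\tau$. They are marked, so $x\in X$. Add $f(C)/2$ to $\mu(x)$. This decreases the norm of at least $1.8R$ residual tables by $|f(C)|/2$. It increases the norm of each of the other tables, at most $1.2R$ in number, by no more than that amount. This contradicts the minimality of $W$. ∎

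**Lemma 10.** *Given a frame of width $\ell'$, an elementary system on $G$ is simulated by a system of width at most $\ell'$ at cost $O(R^2\ell^2)$.*

*Proof.* Build the new system as follows.

- Replace each variable $\mu$ by $3R$ tables $\nu^j_\sigma$, with the pairwise (P) constraints appearing in Lemma 9.
- For each (L) constraint and each $\sigma$, impose the induced (L) constraint on $G/K^1_\sigma$.
- For each constraint $\mu\mathbf 1_{\{x_i=b\}}=0$, add tables $\omega_\sigma$ on $G/K^{1,i}_\sigma$. The functional $x_i$ is well defined on this quotient, so take it as a coordinate. Require $\omega_\sigma\mathbf 1_{\{x_i=b\}}=0$. Also require that $\omega_\sigma$ and every $\nu^2_\tau$ agree on their common quotient.

The map $E$ takes the corresponding pushforwards. The size grows by a factor $O(R^2)$.

Consider a sparse assignment of defect $\Delta$. Apply Lemma 9 to each old variable, and put $D=3R\Delta/\eta$. The decoded assignment is sparse.

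The left side of an old (L) constraint has at most $3s$ nonzero entries. Its pushforward to each $G/K^1_\sigma$ has norm at most $\Delta+3D$. By (C1), its own norm is at most $2(\Delta+3D)$.

For an (S) constraint, $\omega_\sigma-\mu/K^{1,i}_\sigma$ has at most $2s$ nonzero entries. Its pushforward modulo each $K^2_\tau$ has norm at most $\Delta+D$. By (C1), its norm is at most $2(\Delta+D)$. Thus the pushforward of $\mu\mathbf 1_{\{x_i=b\}}$ to $G/K^{1,i}_\sigma$, and hence to $G/K^1_\sigma$, has norm at most $3\Delta+2D$. A last use of (C1) gives $\|\mu\mathbf 1_{\{x_i=b\}}\|\le6\Delta+4D$.

All decoding errors and old defects are therefore $O(R\ell^2\Delta)$. ∎

### 3.4 Two frames

The first frame reduces the width by a power.

**Lemma 11.** *If $\ell=a^3$ is large and $c_1\log\ell\le k+2\le\ell$, there is a frame with $R=\ell^{O(1)}$ and width at most $(2k+5)a^2$.*

*Proof.* Take the $(4s,\ell^{-3})$-condenser of Lemma 8 with $\beta=1$, and restrict its maps $h_\sigma$ to $\mathbb F_2^a$. Regard $G$ as the space of $a\times a\times a$ arrays. Let $K^j_\sigma$ be the kernel of applying $h_\sigma$ along axis $j$. For $i=(i_1,i_2,i_3)$, let $K^{1,i}_\sigma$ be the kernel of applying $y\mapsto(h_\sigma y,y_{i_1})$ along axis 1. The width bound follows.

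Each quotient is again a space of arrays with sides at most $a$. Applying $h_\sigma$ along an axis is a shared-seed product of at most $a^2$ copies of $h_\sigma$. Each map in (F1) does this along at most two axes. By (C2), its error is at most $2a^2\ell^{-3}\le\eta$.

For (F2), apply the condenser property to $\{0,y\}$. It shows that a nonzero $y$ is killed by at most a $2\ell^{-3}$ fraction of the $h_\sigma$. Thus any $R/2$ of these maps have trivial common kernel.

Write $A_\sigma$ and $B_\tau$ for the maps along axes $j'$ and $j''$. Write the nonempty cosets as
$$C'_\sigma=\{x:A_\sigma x=p_\sigma\},\qquad C''_\tau=\{x:B_\tau x=q_\tau\}.$$
Maps along different axes commute, so $B_\tau p_\sigma=A_\sigma q_\tau$ whenever these cosets meet.

Call $\sigma$ *typical* if $C'_\sigma$ misses at most $R/(20a)$ of the $C''_\tau$. By Markov's inequality, at least $(1-280a\eta)R\ge0.9R$ seeds are typical. Choose a set $\Sigma$ of at most $a$ typical seeds whose maps have trivial common kernel. There are linear maps $L_\sigma$ with $\sum_{\sigma\in\Sigma}L_\sigma h_\sigma=I$. Let them act along axis $j'$, and put
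$$x=\sum_{\sigma\in\Sigma}L_\sigma p_\sigma .$$

At least $0.95R$ of the cosets $C''_\tau$ meet every $C'_\sigma$ with $\sigma\in\Sigma$. For these,
$$B_\tau x=\sum_{\sigma\in\Sigma}L_\sigma A_\sigma q_\tau=q_\tau ,$$
so they contain $x$. For any typical $\sigma$, it follows that $B_\tau(p_\sigma-A_\sigma x)=0$ for at least $0.9R$ seeds $\tau$. Hence $A_\sigma x=p_\sigma$, which proves (F2). ∎

The second frame brings the width down to nearly $k$.

**Lemma 12.** *If $k$ is large and $(1+\delta)k<\ell\le k^7$, there is a frame with $R=\ell^{O_\delta(1)}$ and width at most $(1-\delta/30)\ell$.*

*Proof.* Put $t=\lfloor\delta\ell/20\rfloor$. Apply Lemma 8 with $\beta=\delta/4$ and $b=k+2+2t$. The output dimension is at most
$$(1+\delta/4)(k+2+2t)\le(1-3\delta/8)\ell+2.5t+2.5\le\ell-t .$$
So we can choose $K_\sigma\subseteq\ker h_\sigma$ of dimension exactly $t$. Set $K^j_\sigma=K_\sigma$ for all $j$, and $K^{1,i}_\sigma=K_\sigma\cap\{x_i=0\}$. The width is at most $\ell-t+1\le(1-\delta/30)\ell$.

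Let $K$ be any subspace of dimension at most $2t$. A set $T\subseteq G/K$ of size at most $4s$ has a preimage $\tilde T\subseteq G$ of size $|T||K|\le2^b$. The map $h_\sigma$ takes at most $|K|$ values on each coset of $K+K_\sigma$. So the image of $T$ in $G/(K+K_\sigma)$ has at least $|h_\sigma(\tilde T)|/|K|$ points. Therefore $G/K\to G/(K+K_\sigma)$ is a $(4s,\ell^{-3})$-condenser. Applying this once or twice gives (F1).

The condenser property for the set $K$ gives $\Pr(K\cap K_\sigma\ne\{0\})\le2\ell^{-3}$. In (F2), the three subspaces therefore have a direct sum for all but a $4\ell^{-3}$ fraction of pairs $(\sigma,\tau)$.

Three pairwise intersecting cosets of such subspaces meet in a single common point. Indeed, the three differences between their pairwise intersection points lie in the respective subspaces and sum to zero, so they vanish.

Let $P(x)$ be the fraction of $\sigma$ with $C\cap C'_\sigma=\{x\}$, and define $Q(x)$ in the same way from the $C''_\tau$. We have shown that $\sum_xP(x)Q(x)\ge0.99$. Both $P$ and $Q$ have total mass at most one. Hence some $x$ has $P(x)\ge0.99$, and then $Q(x)\ge0.98$. This proves (F2). ∎

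### 3.5 Completing the reduction

Let $m\ge|\varphi|$ be a large upper bound on the numbers of variables and clauses. Put $k=\lceil C\log_2m\rceil$, where $C=C(\delta)$ is a large constant.

**The initial system.** Take one table $\mu_0$ indexed by truth assignments. For each clause, split at most three times to isolate the restriction of $\mu_0$ to assignments that violate the clause. Require that last table to be zero. This system has size $O(m)$ and width at most $m$.

The point mass at a satisfying assignment $a$ extends to a solution $\mu^a$ in which every table is a unit point mass or zero.

Conversely, let $\mu$ have defect $\Delta$. By (5), the mass of $\mu_0$ on assignments violating a given clause is at most $10\Delta$. Restrict $\mu_0$ to the satisfying assignments and recompute the other tables. This gives $\mu^*\in\operatorname{span}\{\mu^a\}$ with
$$|\mu-\mu^*|=O(m)\operatorname{def}(\mu). \tag{7}$$

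**First phase.** While the width $\ell$ exceeds $k^7$, round it up to a cube, apply Lemma 7, and apply Lemma 10 with the frame of Lemma 11. The new width is at most $6k\ell^{2/3}\le\ell^{5/6}$. A round costs $\ell^{O(1)}$, so the whole phase costs
$$m^{O(1+5/6+(5/6)^2+\cdots)}=m^{O(1)} .$$

**Second phase.** While the width exceeds $(1+\delta)k$, apply Lemmas 7 and 10 with the frame of Lemma 12. There are $O_\delta(\log k)$ rounds, each of cost $k^{O_\delta(1)}$. The phase costs $2^{O_\delta(\log^2k)}=m^{o(1)}$.

For large $m$, the total cost $B$ is thus at most $m^{c'}$, where $c'$ does not depend on $C$. The final system has $O(mB)$ tables, each with at most $s^{1+\delta}$ entries. All the constructions above take polynomial time, so we can write the system out and compute a basis of its solution space $V\subseteq\mathbb R^N$. Pad with zero coordinates if $N<s$.

Let $E$ be the composed encoding and put $w_a=E\mu^a$. Each table of $w_a$ is a unit point mass or zero, and at least one is nonzero. So $w_a$ is a nonzero 0/1 vector in $V$ with $O(mB)$ ones.

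Now take $v\in V$, and let $\nu$ retain its $s$ largest entries. Then $\nu$ is sparse and $\operatorname{def}(\nu)\le3\operatorname{tail}_s(v)$. The simulation property and (7) give $\mu^*\in\operatorname{span}\{\mu^a\}$ with
$$|\nu-E\mu^*|=O(mB)\operatorname{tail}_s(v).$$
Summing over the tables and restoring the deleted entries,
$$\|v-E\mu^*\|_1=O(m^2B^2)\operatorname{tail}_s(v).$$

Choose $C$ so large that the factors $O(mB)$ and $O(m^2B^2)$ are at most $s^\delta$. Both properties of Theorem 4 follow, with $N\le s^{1+2\delta}$. Running the construction with $\delta/2$ in place of $\delta$ completes the proof. ∎

## 4. Proof of Proposition 3

**(a)** Form $\lfloor n/d\rfloor$ disjoint blocks of $d$ observations and interpolate each nonsingular block. Return the first candidate with the smallest median absolute residual. This estimator is equivariant.

If fewer than $\lfloor n/d\rfloor\le n/4$ observations are replaced, some block is intact, and its candidate has bounded median residual. The winner then has bounded residuals on at least $n/4\ge d$ original observations. By general position it is bounded. Finally, $\lfloor n/d\rfloor/n\ge1/(2d)$.

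**(b)** For every $u\ne0$,
$$\Pr\big(|\langle x,u\rangle|\le\lambda(u)/4\big)<0.18,\qquad \Pr\big(|\langle x,u\rangle|>20\lambda(u)\big)<0.06 .$$
Slabs in $\mathbb R^d$ have VC dimension $O(d)$. So, with probability $1-e^{-\Omega(n)}$, at most $n/4$ samples are corrupted and
$$\#\{i:|\langle x_i,u\rangle|\le\lambda(u)/4\}\le n/4\qquad\text{for all }u\ne0. \tag{8}$$
On this event $F(\theta^*)\le1$.

Suppose $F(\theta)\le A^2$. Then $Q_{5/8}(\theta)\le6A^2$, so at least $3n/8$ uncorrupted samples satisfy $|\langle x_i,\theta-\theta^*\rangle|\le\sqrt6A+1$. By (8),
$$\operatorname{err}(\theta-\theta^*)\le4.4(\sqrt6A+1). \tag{9}$$
Taking $A=1$ proves (b).

**(c)** A batch of $Cd$ samples is uncorrupted with probability at least $d^{-O(1)}$. Run least squares on polynomially many independent batches. With high probability, all satisfy (8) and one is uncorrupted.

On that batch the error $u$ satisfies $\sum_i\langle x_i,u\rangle^2\le Cd$, because least squares projects the noise. By (8), $\lambda(u)\le6$. On a fresh sample, this candidate's residual exceeds $121$ with probability less than $0.11$. Hence it has $F\le121^2$ on a fresh batch with high probability. Return the candidate that minimizes $F$ on the fresh batch, and apply (9). ∎
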